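\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{Theorem}[prop]{Theorem}
\newtheorem{Lemma}[prop]{Lemma}
\newtheorem{Corollary}[prop]{Corollary}
\newtheorem*{MT}{Main Theorem}
\renewcommand{\Re}{\mathrm{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\eps}{\epsilon}
\newcommand{\rb}{\mathrm b}
\newcommand{\rw}{\mathrm w}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Space-time fluctuations of domino shuffling]{Space-time fluctuations of the domino shuffling algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chhita and Toninelli proved that domino shuffling with periodic edge weights is a growth model in the Anisotropic KPZ class, and that its stationary height fluctuations grow at most logarithmically in time. We determine these fluctuations. For all periodic weights and all non-integer slopes, the large-scale fluctuation field is transported rigidly along the characteristics of the hydrodynamic equation. In every other space-time direction, the height increment over $k$ steps has variance $(\pi^{-2}+o(1))\log k$ and is asymptotically Gaussian. For uniform weights we show in addition that the dynamic exponent is $z=2$, and that on the characteristic the constant drops to $(2\pi^2)^{-1}$ along a set of times of density one. The main tool is a new estimate on how the configuration outside a box affects the dimer measure inside it.
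\end{abstract}

\section{Introduction}

A $(2+1)$-dimensional growth model whose speed $v(\rho)$, as a function of the slope, satisfies $\det D^2v(\rho)\le0$ is expected to fluctuate like the stochastic heat equation with additive noise, up to logarithmic corrections \cite{Wolf,ICM}. This is the Anisotropic KPZ (AKPZ) class. At a fixed time, the prediction is that the stationary interface resembles a Gaussian Free Field, and this is known for several models built on dimers. The prediction for two different times is finer. Fluctuations should travel along the characteristic lines of the equation $\partial_t\phi=v(\nabla\phi)$, and after time $t$ they should be forgotten only on length scales below $t^{1/z}$, with $z=2$. The variance of a height increment should then be logarithmic in $t$, and smaller by a factor two on a characteristic than off it. Exact formulas do not reach this regime, because the known determinantal structures describe space-like separated points only.

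We study these questions for the domino shuffling algorithm \cite{EKLP,Propp} on $\Z^2$, with positive edge weights $\mathtt w$ of arbitrary period $2n$. The main theorem of Chhita and Toninelli \cite{CT} says that the speed $v_{\mathtt w}$ exists, that it is smooth with $\det D^2v_{\mathtt w}<0$ at rough slopes, and that it is singular at smooth slopes. For the fluctuations in time at a rough slope it gives an upper bound: the centered increment over $k$ steps, divided by $\sqrt{\log k}$, is tight. We replace this bound by asymptotics (see Theorem \ref{th:main} for the precise statement).

\begin{MT}[Informal version]
Start the dynamics from the Gibbs measure of slope $\rho\notin\Z^2$, and let $u=-2nDv_{\mathtt w}(\rho)$. On space and time scales of the same order, the fluctuation field is a Gaussian Free Field moving with velocity $u$. For every $u'\ne u$, the increment $h_k(\lfloor ku'\rfloor)-h_0(0)$ has variance $(\pi^{-2}+o(1))\log k$ and satisfies a central limit theorem.

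For uniform weights and any non-extremal slope, transport at length scale $L$ persists up to time $L^{2-\eps}$. For $u'=u$, the variance is at most $((2\pi^2)^{-1}+o(1))\log k$. This bound is attained, with a Gaussian limit, along a set of times of density one.
\end{MT}

For generic weights the non-integer slopes are exactly the rough ones. The choice $u'=0$, which is the increment considered in \cite{CT}, is allowed for all of them except at most one.

The first step of the proof concerns the dimer measure alone. We condition on the configuration outside a box of size $\ell$, and show that in the bulk the inverse Kasteleyn matrix changes by at most $\ell^{-1+\eps}$, with overwhelming probability (Theorem \ref{th:ext}). The boundary condition is rough and we do not analyze it. Instead, a combinatorial inequality gives a crude polynomial bound, and the determinantal formula for covariances improves it to the right exponent. It follows that the exterior affects the local growth rate only through the local slope, up to an error $\ell^{-2+\eps}$. Since shuffling is a heat-bath resampling in both directions of time, this yields the transport of fluctuations. To pass from smooth averages to single faces we use monotonicity: it makes the two-time covariance approximately superharmonic in space, and it turns vanishing covariance into independence.

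\subsection{Related works on AKPZ fluctuations}
For stationary dimer growth models, logarithmic upper bounds in time were proved in \cite{T17,CFT,CT18,CT}. We know of no matching lower bound, and of no limit theorem at time-like separated points. For a densely packed initial condition, Borodin and Ferrari \cite{BF} obtained a central limit theorem and the Gaussian Free Field along space-like paths. For periodic weights, the fixed-time fluctuations in the Aztec diamond were found by Berggren and Nicoletti \cite{BN}. Slow decorrelation along characteristics with $z=2$ is discussed as a conjecture in \cite{ICM}; it was established after a limit that makes the dynamics Gaussian \cite{BCT,BCF}. For the regularized AKPZ equation, the diffusivity is known to diverge logarithmically \cite{CET}. Our estimates do not resolve corrections of that size.

Several ideas below are borrowed. Replacing a current by a linear function of the conserved quantities is the Boltzmann--Gibbs principle of Brox and Rost \cite{BR}; dyadic versions of it appear in \cite{GJ}, and the use of forward and backward martingales goes back to \cite{LZ}. The path switching in Lemma \ref{lem:poly} is in the spirit of \cite{KRS}. Proposition \ref{prop:gap} adapts the volume martingale argument of Laslier and Toninelli \cite{LT}, which builds on \cite{LRS}. The use of association to prove independence is due to Newman \cite{Newman}.

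\medskip
Section \ref{sec:model} contains the model and the precise result. Section \ref{sec:ext} studies the influence of the exterior of a box. Transport is proved in Section \ref{sec:transport}, the variance asymptotics and the central limit theorem in Section \ref{sec:var}, and the results on the characteristic in Section \ref{sec:char}.

\section{Model and results}\label{sec:model}

\subsection{The shuffling algorithm}\label{sec:shuffle}
We follow the conventions of \cite{CT}. Faces are labelled by $\Z^2$. The face $(i,j)$ is \emph{even} at time $k$ if $i+j=k$ mod $2$, and \emph{odd} otherwise. Vertices are colored so that even faces have a white bottom-left vertex. The state at time $k$ is a perfect matching $\eta_k$. Its height function $h_k$ changes by $\mathbf 1_{e\in\eta_k}-1/4$ when an edge $e$ is crossed with its white vertex on the right.

To obtain $\eta_{k+1}$, one acts in each even face. Two parallel dimers are deleted, and a single dimer slides to the opposite side. An empty face receives two horizontal or two vertical dimers, with probabilities proportional to the products of their $\mathtt w_k$-weights, independently of everything else. Then the colors are swapped. The heights of odd faces do not change, and we set $h_0(0)=0$. The weights $\mathtt w_k$ evolve deterministically from $\mathtt w_0=\mathtt w$.

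We use two properties of this rule.
\begin{itemize}
\item \emph{Monotonicity} \cite[Sec.~3.1]{CT}. The height $h_k(f)$ is an increasing function of finitely many initial heights and creation variables, where ``horizontal'' is the larger outcome.
\item \emph{Conditional independence.} Let $\omega_k$ be the collection of height differences between faces that are odd at time $k$. It is a function of $\eta_k$, and also of $\eta_{k+1}$. The four heights around an even face determine whether it has two dimers, none, or one, and in the last case which one. Hence, given $\omega_k$, the sequences $(\eta_i)_{i\le k}$ and $(\eta_i)_{i>k}$ are independent.
\end{itemize}

\subsection{Periodic weights}
Let $\mathtt w$ have period $2n$ in both directions. Slopes are measured per $2n$ lattice steps, and $\rho$ always lies in the open square $|\rho_1|+|\rho_2|<n$. We start from the ergodic Gibbs measure $\pi_{\rho,\mathtt w}$ of slope $\rho$, so that $\eta_k\sim\pi_{\rho,\mathtt w_k}$ \cite[Prop.~2.2]{CT}. We assume one of the following, and in each case we fix a lattice $\Gamma$ of periods with a basis $\gamma_1,\gamma_2$:
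\begin{enumerate}[(A)]
\item $\mathtt w$ is arbitrary and $\rho\notin\Z^2$; here $\Gamma=(2n\Z)^2$;
\item all weights are equal, $n=1$ and $\rho$ is arbitrary; here $\Gamma=\{(i,j):i+j\text{ even}\}$.
\end{enumerate}

For $x\in\Gamma$, let $e_x$ be the top edge of the face $x$. Let $X_k(x)$ be the height at time $k$ of the even face adjacent to $e_x$. That face is odd at time $k+1$, while the other face adjacent to $e_x$ keeps its height and becomes even. Therefore
\begin{equation}\label{eq:incr}
X_{k+1}(x)-X_k(x)=\mathbf 1_{e_x\in\eta_k}-1/4 .
\end{equation}
We write $Y_a(x)=X(x+\gamma_a)-X(x)$ and $Y_a=Y_a(0)$ for $a=1,2$, dropping the time index when it is fixed.

We now recall what we need from \cite[Secs.~4, 5]{KOS}. Absorb the magnetic field $B(\rho)$ into the weights and use real periodic Kasteleyn signs. Then $\pi=\pi_{\rho,\mathtt w_k}$ is determinantal: if $K=K_k$ is the Kasteleyn operator, the kernel at the edges $e=(\rw,\rb)$ and $e'=(\rw',\rb')$ is $K(\rw,\rb)K^{-1}(\rb,\rw')$. Under (A) or (B), the characteristic polynomial $P$ associated with $\Gamma$ has exactly two zeros on the unit torus. They are simple, non-real and complex conjugate, and $\rho\mapsto B(\rho)$ is a local diffeomorphism. Moreover
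\begin{equation}\label{eq:kernel}
K^{-1}(\rb,\rw)=2\Re\,\frac{p(\rb)q(\rw)}{\xi(\rb-\rw)}+O(|\rb-\rw|^{-2}).
\end{equation}
Here $\xi:\mathbb R^2\to\mathbb C$ is a real-linear isomorphism, and $p(\rb)q(\rw)$ is a non-zero multiple of the adjugate Kasteleyn matrix at one of the zeros, which has rank one. For $x\in\Gamma$ we have $p(\rb+x)=\chi(x)p(\rb)$ and $q(\rw+x)=\bar\chi(x)q(\rw)$, where $\chi$ is a unitary character with $\chi^2\not\equiv1$.

For an edge $e=(\rw,\rb)$ put
\[
j(e)=K(\rw,\rb)p(\rb)q(\rw),\qquad j'(e)=K(\rw,\rb)p(\rb)\bar q(\rw).
\]
Thus $j$ is $\Gamma$-periodic, while $j'(e+x)=\chi(x)^2j'(e)$. We extend $j$ and $j'$ linearly to real combinations of edge indicators, ignoring additive constants. By Jacobi's formula for the derivatives of $P$, which are also the coefficients of $\xi$,
\begin{equation}\label{eq:j}
j(Y_a)=\pm\frac{\xi(\gamma_a)}{2\pi\mathrm i},\qquad a=1,2,
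\end{equation}
with the same sign for both values of $a$.

In a suitable periodic gauge, the operators $K_k$ stay in a compact set $\mathcal K$ of operators with the above properties. Also, all $\rho$-derivatives of $\pi_{\rho,\mathtt w_k}(e\in\eta)$ are bounded near $\rho$, uniformly in $k$. For case (A) see \cite[Lemmas 4.3, 4.4 and their proofs]{CT}; in case (B), $K_k$ takes only two values. The error in \eqref{eq:kernel} comes from a Taylor expansion at the zeros, so it is uniform on $\mathcal K$. All our estimates will be uniform on $\mathcal K$.

\subsection{Statement of the main theorem}
A hat denotes centering, as in $\hat h_k=h_k-\E h_k$. The characteristic velocity, in lattice units per step, is
\[
u=-2n\,Dv_{\mathtt w}(\rho),\qquad\text{where}\quad v_{\mathtt w}(\rho)=\lim_{k\to\infty}\frac1k\E[h_k(0)-h_0(0)].
\]
A sequence of pairs $(k,L)$ with $L\to\infty$ is called \emph{admissible} if $k=O(L)$ in case (A), or if $k\le L^{2-\eps}$ for some fixed $\eps>0$ in case (B).

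\begin{Theorem}\label{th:main}
Assume (A) or (B).
\begin{enumerate}[(i)]
\item For every $\varphi\in C^\infty_c(\mathbb R^2)$ and admissible $(k,L)$,
\[
\frac1{L^2}\sum_{f\in\Z^2}\Big[\varphi\Big(\frac{f-ku}L\Big)\hat h_k(f)-\varphi\Big(\frac fL\Big)\hat h_0(f)\Big]\longrightarrow0\quad\text{in }L^2 .
\]
\item Let $(k,f)$ vary so that $(k,L)$ is admissible for $L=|f-ku|$. Then
\[
\frac{\Var(h_k(f)-h_0(0))}{\log L}\to\frac1{\pi^2},\qquad
\frac{\hat h_k(f)-\hat h_0(0)}{\sqrt{\log L}}\Rightarrow\mathcal N\Big(0,\frac1{\pi^2}\Big).
\]
\item In case (B), if $|f_k-ku|\le k^{1/2+o(1)}$, then
\[
\limsup_{k\to\infty}\frac{\Var(h_k(f_k)-h_0(0))}{\log k}\le\frac1{2\pi^2}.
\]
If $|f_k-ku|=O(1)$, there is a set of integers of density one along which this ratio tends to $(2\pi^2)^{-1}$ and $(\hat h_k(f_k)-\hat h_0(0))/\sqrt{\log k}\Rightarrow\mathcal N(0,(2\pi^2)^{-1})$.
\end{enumerate}
\end{Theorem}

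We add some remarks on the statement.
\begin{itemize}
\item If $Dv_{\mathtt w}(\rho)\ne0$, then (ii) gives, for any fixed face $f$,
\[
\Var(h_k(f)-h_0(f))\sim\pi^{-2}\log k,
\]
together with the central limit theorem. By \cite[Th.~2.3 and the comments after it]{CT}, $-Dv_{\mathtt w}(\rho)$ is the point where the Aztec diamond limit shape has gradient $\rho$. So $Dv_{\mathtt w}$ vanishes at no more than one rough slope. For uniform weights this slope is $\rho=0$, and (iii) applies to it.
\item At time zero the field converges to the Gaussian Free Field \cite{Kenyon}. So (i) identifies the joint limit at any finite number of times.
\item In case (B), if $|f-ku|=k^{\alpha+o(1)}$ with $\alpha>1/2$, the variance is asymptotic to $\alpha\pi^{-2}\log k$. By (iii), this formula cannot be continued to the characteristic itself, where it saturates at $\alpha=1/2$. This is the sense in which $z=2$.
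\item Three questions are left open. We do not treat rough integer slopes for non-uniform weights; these occur only for non-generic $\mathtt w$. We prove (iii) only for uniform weights. We do not remove the exceptional set of times in (iii).
\end{itemize}

\emph{Notation.} We write $\|\cdot\|$ for the $L^2$ norm of a random variable. In identities between random variables, $O(\cdot)$ and $o(\cdot)$ refer to this norm. We identify the plane with $\mathbb C$ through the map $\xi$ of $K_0$, scaled so that $\Gamma$ has covolume one. Lengths, the discs $B_r$ and the Laplacian $\Delta$ refer to this identification, and $\la x\ra=1+|x|$.

Put $X(g)=\sum_{x\in\Gamma}g(x)X(x)$. Given a smooth compactly supported probability density $\varphi$, let $X^r(z)$ be the average of $X$ with weights proportional to $\varphi((x-z)/r)$. For a set $\Lambda$ of faces, $\G_\Lambda$ is generated by the edges that border no face of $\Lambda$. Finally, $Q_\ell=\{-\ell,\dots,\ell\}^2$ and $\G_\ell=\G_{Q_\ell}$.

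\section{The influence of the exterior}\label{sec:ext}

In this section there is no dynamics. We fix $K\in\mathcal K$, with Gibbs measure $\pi$.

\subsection{Equilibrium estimates}
The following lemma is the variance formula of \cite{KOS} with a bounded error.

\begin{Lemma}\label{lem:var}
$\Var(X(x)-X(0))=\pi^{-2}\log\la x\ra+O(1)$. Consequently,
\begin{gather}
\|\hat X(g)\|\le C\quad\text{if }\textstyle\sum g=0,\ |g|\le r^{-2}\text{ and }\operatorname{diam}\operatorname{supp}g\le Cr,\label{eq:smooth}\\
\|\hat X^r(0)-\hat X^R(0)\|^2=(2\pi^2)^{-1}\log(R/r)+O(1)\quad\text{for }r\le R.\label{eq:scales}
\end{gather}
Likewise $\|\hat X(0)-\hat X^R(0)\|^2=(2\pi^2)^{-1}\log R+O(1)$.
\end{Lemma}

\begin{proof}
By \eqref{eq:kernel} and \eqref{eq:j}, for suitable constants $c_{ab}$,
\[
\Cov(Y_a(y),Y_b(0))=-\frac1{2\pi^2}\Re\frac{\xi(\gamma_a)\xi(\gamma_b)}{\xi(y)^2}+\frac{\Re(c_{ab}\chi(y)^2)}{|\xi(y)|^2}+O(|y|^{-3}).
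\]
Write the variance as the covariance of the sums of gradients along two paths from $0$ to $x$. Take each path to consist of boundedly many segments parallel to $\gamma_1$ or $\gamma_2$. Let the two paths leave each endpoint in non-parallel directions, and otherwise keep a distance of order $|x|$. Up to $O(1)$, the first term gives a double integral equal to $\pi^{-2}\log|x|+O(1)$. The second gives $O(1)$ by summation by parts, since $\chi(\gamma_a)^2\ne1$ for some $a$. The third gives $O(1)$. The other claims follow from $\Var X(g)=-\frac12\sum g(x)g(y)\Var(X(x)-X(y))$, valid when $\sum g=0$.
\end{proof}

\begin{Lemma}\label{lem:cum}
Consider a determinantal measure whose kernel is bounded by $C/\la e-e'\ra$ on $B_r$. Let $S=\sum_{e\in B_r}a_e\mathbf 1_e$, with cumulants $\kappa_m$. Then $\Var S\le C\log r\sum a_e^2$. For $m\ge2$, we have $|\kappa_m|\le C_mr^m\log r$ if $|a_e|\le1$, and $|\kappa_m|\le C_m\log^2r$ if $|a_e|\le1/\la e\ra$.
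\end{Lemma}

\begin{proof}
The first bound holds because covariances are $O(\la e-e'\ra^{-2})$. If $\mathsf K$ is the kernel, $\kappa_m$ is a linear combination of traces $\mathrm{Tr}(a^{m_1}\mathsf K\cdots a^{m_i}\mathsf K)$ with $m_1+\dots+m_i=m$ \cite{Sosh}. For $i=1$ the trace is $O(\sum a_e^2)$. For $i\ge2$ it is at most $C\|T\|_{\rm op}^{i-2}\|T\|_{\rm HS}^2$, where $T(e,e')=|a_ea_{e'}|^{1/2}/\la e-e'\ra$. In the first case $\|T\|_{\rm op}\le Cr$ and $\|T\|^2_{\rm HS}\le Cr^2\log r$. In the second, $\|T\|_{\rm op}\le C$ by Schur's test with the function $1/\la e\ra$, and $\|T\|_{\rm HS}^2\le C\log^2r$.
\end{proof}

Averaging over paths that follow straight segments shows that $X(0)-X^r(0)$ is a statistic of the second type, up to additive and multiplicative constants. So is $X^r(x)-X^r(0)$ for $|x|\le r$. In particular
\begin{equation}\label{eq:mom}
\E|\hat h(f)-\hat h(f')|^m\le C_m\log^m(2+|f-f'|).
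\end{equation}
On the boundary of a large box the height is therefore typically within sublinear distance of a plane of non-extremal slope. Such boundary values extend to a matching that contains any prescribed edge near the center. By the Gibbs property every edge has positive probability, and by compactness
\begin{equation}\label{eq:pos}
c\le\pi(e\in\eta)\le1-c\quad\text{for all edges }e.
\end{equation}

\subsection{The conditional inverse Kasteleyn matrix}
Given $\G_\ell$, the configuration in $Q_\ell$ is a dimer model on a square from which some boundary vertices have been removed. The restriction of $K$ is a Kasteleyn matrix for this graph. Call $G$ its inverse, which is $\G_\ell$-measurable. Put $D=G-K^{-1}$ and $\|D\|_s=\max_{\rb,\rw\in B_s}|D(\rb,\rw)|$.

\begin{Theorem}\label{th:ext}
Fix $\eps\in(0,1/10)$ and $N\ge1$, and let $r=\ell^{1-\eps}$. Outside an event of probability $O(\ell^{-N})$, we have $\|D\|_{6r}\le\ell^{-1+3\eps}$, and for all edges $e$ in $B_{3r}$,
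\begin{equation}\label{eq:ext}
\pi(e\in\eta\mid\G_\ell)-\pi(e\in\eta)=\Re\big[j(e)\alpha(e)+j'(e)\beta(e)\big]+O(\ell^{-2+4\eps}).
\end{equation}
Here $\alpha$ and $\beta$ are random smooth functions on $B_{3r}$, of size $O(\ell^{-1+3\eps})$ and with gradients $O(\ell^{-2+4\eps})$, and $\alpha$ is a holomorphic function of $\xi$.
\end{Theorem}

The starting point is a crude bound, proved at the end of this section.

\begin{Lemma}\label{lem:poly}
If $\rb,\rw$ are interior vertices of $Q_\ell$, then $\E|G(\rb,\rw)|\le C\la\rb-\rw\ra$.
\end{Lemma}

\begin{proof}[Proof of Theorem \ref{th:ext}]
Fix $c>0$ with $B_{c\ell}\subset Q_{\ell/2}$.

\emph{Step 1: a Cauchy formula.} Let $6s\le c\ell$. Let $\theta$ be a cutoff equal to $1$ on $B_{4s}$ and to $0$ outside $B_{5s}$, with gradient $O(1/s)$. Since $KD=DK=0$ in $B_{6s}$,
\[
\theta D\theta=K^{-1}EK^{-1},\qquad E:=K\theta D\theta K=[K,\theta]D[\theta,K].
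\]
The entries of $E$ are $O(\|D\|_{6s}/s^2)$. They vanish unless both indices are within bounded distance of $B_{5s}\setminus B_{4s}$. Write $p_+=p$ and $p_-=\bar p$, and similarly for $q$, $\xi$ and $j$. Inserting \eqref{eq:kernel} gives, on $B_{3s}\times B_{3s}$,
\begin{equation}\label{eq:cauchy}
D(\rb,\rw)=\sum_{\sigma,\tau=\pm}p_\sigma(\rb)q_\tau(\rw)c_{\sigma\tau}(\rb,\rw)+O(\|D\|_{6s}/s),
\end{equation}
where
\[
c_{\sigma\tau}(z,z')=\sum_{\rw_1,\rb_1}\frac{q_\sigma(\rw_1)E(\rw_1,\rb_1)p_\tau(\rb_1)}{\xi_\sigma(z-\rw_1)\,\xi_\tau(\rb_1-z')}.
\]
These functions are holomorphic in $\xi_\sigma(z)$ and $\xi_\tau(z')$. They are $O(\|D\|_{6s})$, with gradients $O(\|D\|_{6s}/s)$, and $c_{-\sigma,-\tau}=\overline{c_{\sigma\tau}}$.

The left side of \eqref{eq:ext} equals $K(\rw,\rb)D(\rb,\rw)$. So \eqref{eq:ext} follows from the bound on $\|D\|_{6r}$ by taking $s=r$, $\alpha(z)=2c_{++}(z,z)$ and $\beta(z)=2c_{+-}(z,z)$. It remains to prove that bound.

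\emph{Step 2: a good event.} For an edge $e$ of the fundamental domain and a square $I\subset Q_{\ell/2}$, let $S_{e,I}=\sum_{x\in\Gamma\cap I}\mathbf 1_{e+x}$. There are polynomially many such variables. By Lemmas \ref{lem:poly} and \ref{lem:cum} and Markov's inequality, with probability $1-O(\ell^{-N})$,
\begin{equation}\label{eq:good}
\|D\|_{c\ell}\le\ell^{N+6}\quad\text{and}\quad\Var(S_{e,I}\mid\G_\ell)\le\ell^{2+\eps}\ \text{ for all }e,I.
\end{equation}
We claim that \eqref{eq:good} implies $\|D\|_{6r}\le\ell^{-1+3\eps}$ for all large $\ell$.

\emph{Step 3: compactness.} Suppose that the claim fails along a sequence of sizes $\ell\to\infty$, operators $K$ and boundary conditions. We may assume that $K$ converges. Between the radii $6r$ and $c\ell$, the quantity $\|D\|_s$ grows by a factor at most $\ell^{N+7}$, while the radius grows by a factor of order $\ell^\eps$. Hence there is $s\in[6r,c\ell/6]$ with
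\[
\|D\|_{6s}\le C_{N,\eps}A,\qquad A:=\|D\|_s\ge\ell^{-1+3\eps}.
\]
By Montel's theorem, along a subsequence $A^{-1}c_{\sigma\tau}(s\,\cdot,s\,\cdot)$ converges uniformly on $B_2\times B_2$ to a real-analytic function $c^*_{\sigma\tau}$. By \eqref{eq:cauchy} and the definition of $A$, the four limits are not all zero.

For distinct edges, the conditional covariance of $\mathbf 1_e$ and $\mathbf 1_{e'}$ is
\[
-K(\rw,\rb)K(\rw',\rb')G(\rb,\rw')G(\rb',\rw).
\]
Let $I,I'\subset B_2$ be disjoint closed squares. Between $sI$ and $sI'$ we have $K^{-1}=O(1/s)=o(A)$, so $G$ may be replaced by the sum in \eqref{eq:cauchy}. When we sum over translates of $e$ and $e'$, the terms that contain a factor $\chi^{\pm2}$ average to zero. Thus
\[
\frac{\Cov(S_{e,sI},S_{e',sI'}\mid\G_\ell)}{A^2s^4}\longrightarrow-\sum_{\sigma,\tau}j_\sigma(e)j_\tau(e')\int_I\int_{I'}c^*_{\sigma\tau}(z,z')\,c^*_{\tau\sigma}(z',z)\,dz'dz .
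\]
By \eqref{eq:good} and the Cauchy--Schwarz inequality, the left side is $O(\ell^{-\eps})$. So the limit is zero. By \eqref{eq:j}, the vectors $(j_+(e),j_-(e))$ span $\mathbb C^2$. Hence each of the four integrals vanishes, for all $I$ and $I'$, and
\[
c^*_{\sigma\tau}(z,z')\,c^*_{\tau\sigma}(z',z)\equiv0 .
\]
By analyticity, one of the two factors vanishes identically. For $\sigma=\tau$ this gives $c^*_{\sigma\sigma}\equiv0$. For $\sigma\ne\tau$ it gives $c^*_{+-}\equiv c^*_{-+}\equiv0$, because these two functions are conjugate. This is a contradiction.
\end{proof}

\begin{Corollary}\label{cor:J}
Let $J$ be a centered linear combination of edge indicators near the origin, with bounded coefficients and $j(J)=j'(J)=0$. Then $\|\E[J\mid\G_\ell]\|\le C_\eps\ell^{-2+\eps}$ for every $\eps>0$.
\end{Corollary}

\begin{proof}
In \eqref{eq:ext}, replace $\alpha$ and $\beta$ by their values at the origin.
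\end{proof}

\begin{Corollary}\label{cor:clt}
Let $A=\hat X(0)-\hat X^R(0)$, and let $\Lambda$ contain the faces in $B_R$. As $R\to\infty$, we have $\|\E[A\mid\G_\Lambda]\|=o(\sqrt{\log R})$ and, for each $a\in\mathbb R$,
\[
\E\big[e^{\mathrm iaA/\sqrt{\log R}}\mid\G_\Lambda\big]\to e^{-a^2/(4\pi^2)}\quad\text{in }L^1 .
\]
\end{Corollary}

\begin{proof}
By the tower property we may take $\Lambda=Q_\ell$, with $\ell$ of order $R$. Put $r'=\ell^{1-4\eps}$ and $A'=\hat X(0)-\hat X^{r'}(0)$. By \eqref{eq:scales}, $\|A-A'\|^2\le C\eps\log R+C$.

The coefficients of $A'$ are $O(1/\la e\ra)$ and are supported in $B_{Cr'}$. On the good event of Theorem \ref{th:ext}, $|D|\le\ell^{-\eps}/r'$ there. So conditioning changes the mean and the variance of $A'$ by $O(\ell^{-\eps}\log\ell)$. Moreover Lemma \ref{lem:cum} applies to the conditional measure, so the conditional cumulants of $A'/\sqrt{\log R}$ of every order $m\ge5$ tend to zero. By Janson's theorem \cite{Janson}, convergence of the first two cumulants and vanishing of all cumulants beyond some order imply a Gaussian limit. Its variance is $(1-4\eps)/(2\pi^2)$. Now let $\eps\to0$.
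\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:poly}]
Work on the torus $\mathbb R^2/m\Gamma$. Let $Z$ be its partition function, and $Z(\rb,\rw)$ the partition function with $\rb$ and $\rw$ removed. Put $M(\rb,\rw)=Z(\rb,\rw)/Z$. Let $K_1,\dots,K_4$ be the Kasteleyn matrices with periodic or antiperiodic boundary conditions.

The zeros of $P$ are non-real. So for infinitely many $m$ they are at distance at least $c/m$ from the points whose coordinates are $2m$-th roots of unity. Along these $m$, the Riemann sums $K_i^{-1}(\rb,\rw)$ converge to $K^{-1}(\rb,\rw)$, and the torus measures converge to $\pi$, as in \cite[Sec.~4.3]{KOS}. All limits below are taken along this sequence.

A cofactor of a Kasteleyn matrix is a signed sum over matchings of the graph with two vertices removed. This has two consequences. First, summing over the configuration outside $Q_\ell$, the torus expectation of the local function $|G(\rb,\rw)|$ is at most $M(\rb,\rw)$. Second, since $Z\le2\max_i|\det K_i|$,
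\begin{equation}\label{eq:Mlow}
\liminf M(\rb,\rw)\ge\tfrac12|K^{-1}(\rb,\rw)| .
\end{equation}

We claim that whenever $e=(\rw,\rb')$ is an edge,
\begin{equation}\label{eq:switch}
|K(\rw,\rb')|\,M(\rb,\rw)\,M(\rb',\rw')\le M(\rb,\rw').
\end{equation}
If $\rb=\rb'$ or $\rw=\rw'$, this says that the probability of $e$ is at most one. Otherwise, superimpose a matching that misses $\rb,\rw$ and a matching that misses $\rb',\rw'$. The result consists of cycles, double edges and two paths. By parity, no path joins $\rw$ to $\rb'$. So adding $e$ merges the two paths into a single path from $\rb$ to $\rw'$. Give its odd-numbered edges to the first matching and its even-numbered edges to the second, leaving the rest unchanged. We obtain a perfect matching and a matching that misses $\rb,\rw'$. Deleting $e$ from the path recovers the original pair, so the map is injective. This proves \eqref{eq:switch}.

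On edges, $M$ is bounded above and below by \eqref{eq:pos}. Apply \eqref{eq:switch} with $(\rb',\rw')$ or $(\rb,\rw)$ an edge. It shows that $M$ changes by a bounded factor when either argument moves a bounded distance.

Let $\rb,\rw$ be far apart. Within bounded distance of them there is a pair with $|p\,q|\ge c$. Translating its black vertex by a basis vector $\gamma_a$ with $\chi(\gamma_a)\notin\mathbb R$ rotates the phase of $pq$. By \eqref{eq:kernel}, one of these two pairs has $|K^{-1}|\ge c/|\rb-\rw|$. With \eqref{eq:Mlow} we conclude that $\liminf M(\rb,\rw)\ge c/\la\rb-\rw\ra$ for all $\rb,\rw$.

Finally, use \eqref{eq:switch} with $\rb'$ adjacent to $\rw$ and $\rw'$ adjacent to $\rb$. The right side is bounded, so $\limsup M(\rb,\rw)\le C\la\rb-\rw\ra$.
\end{proof}

\section{Transport along the characteristics}\label{sec:transport}

\subsection{The velocity}
Define
\[
u_k=-2nD_\rho\,\pi_{\rho,\mathtt w_k}(e_0\in\eta)=u_{k,1}\gamma_1+u_{k,2}\gamma_2,\qquad s_k=u_0+\dots+u_{k-1}.
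\]
By \eqref{eq:incr}, the Ces\`aro means of $\pi_{\rho,\mathtt w_k}(e_0\in\eta)-1/4$ converge to $v_{\mathtt w}(\rho)$. Their second derivatives are uniformly bounded, so the gradients converge too. Hence $s_k=ku+o(k)$. In case (B) the sequence $u_k$ has period two and $s_k=ku+O(1)$. In both cases $s_k-ku=o(L)$ for admissible $(k,L)$.

\begin{Lemma}\label{lem:vel}
At time $k$, the observable $J_k=\hat{\mathbf 1}_{e_0}+u_{k,1}\hat Y_1+u_{k,2}\hat Y_2$ satisfies $j(J_k)=0$.
\end{Lemma}

\begin{proof}
Regard $P$, without magnetic field, as a function of $\zeta=B+\mathrm i\theta\in\mathbb C^2$, the logarithms of its two arguments. The probability of an edge $e$ is the integral over $\theta$ of $F_e(\zeta)/P(\zeta)$, with $F_e$ holomorphic. At the two zeros, $F_e$ equals $j(e)$ and $\bar j(e)$, up to factors that do not depend on $e$. In the sense of distributions,
\[
(\partial_{B_a}+\mathrm i\partial_{\theta_a})P^{-1}=2\pi\,\delta_0(P)\,\overline{\partial_{\zeta_a}P}.
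\]
Multiply by $F_e$ and integrate over $\theta$. This gives $\partial_{B_a}\pi(e\in\eta)=\Re(\lambda_aj(e))$, with $\lambda_a$ independent of $e$. So if a linear observable has $j=0$, its mean has zero derivative in $B$, and hence in $\rho$.

By \eqref{eq:j} there are unique real $U_1,U_2$ with $j(\mathbf 1_{e_0}+U_1Y_1+U_2Y_2)=0$. The mean of $Y_a$ is $\rho\cdot\gamma_a/(2n)$. Differentiating in $\rho$ gives $U_1\gamma_1+U_2\gamma_2=u_k$.
\end{proof}

\subsection{The Boltzmann--Gibbs principle}

\begin{Theorem}\label{th:transport}
For every smooth compactly supported density $\varphi$ and admissible $(k,L)$, we have $\|\hat X^L_k(z+s_k)-\hat X^L_0(z)\|\to0$, uniformly in $z$.
\end{Theorem}

This implies Theorem \ref{th:main}(i). Indeed, replacing $s_k$ by $ku$ costs $o(1)$ by \eqref{eq:smooth}. Averaging over another coset of $\Gamma$ costs $O(L^{-1}\sqrt{\log L})$ by Lemma \ref{lem:cum}. Finally, every test function is a linear combination of densities.

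We call a random variable \emph{$\ell$-local} if it depends only on the edges of the faces in $Q_{\ell+1}$ and has zero mean given $\G_\ell$. Translates of an $\ell$-local variable $d$ at distance more than $C\ell$ are orthogonal. So, with $\tau_x$ denoting translation,
\begin{equation}\label{eq:orth}
\Big\|\sum_{x\in\Gamma}g(x)\tau_xd\Big\|^2\le C\ell^2\,\|d\|^2\sum_xg(x)^2 .
\end{equation}

\begin{Lemma}\label{lem:split}
Let $d$ be $\ell$-local, with $|d|\le C$. Then $d=d^0+d^1+d^2$, where $d^0$ and $d^1$ are $\ell$-local and have zero mean when the even, respectively odd, faces of $Q_\ell$ are resampled. In case (A) one can take $d^2=0$ and $\|d^0\|+\|d^1\|\le C(\ell)$. In case (B), for any fixed $\eps,N>0$, one can take
\[
\|d^0\|+\|d^1\|\le C\ell^{1+\eps}\|d\|,\qquad\|d^2\|\le C\ell^{-N}.
\]
\end{Lemma}

The lemma is proved in Section \ref{sec:gap}.

\begin{proof}[Proof of Theorem \ref{th:transport}]
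Let $\varphi_i$ be the normalized weights that define $X^L(z+s_i)$. By Poisson summation, the normalizing sum does not depend on $i$, up to a relative error smaller than any power of $L$. By \eqref{eq:incr} and summation by parts,
\[
\hat X_{i+1}(\varphi_{i+1})-\hat X_i(\varphi_i)=\sum_x\varphi_{i+1}(x)\,\tau_xJ_i(\eta_i)+\hat X_i(g_i),
\]
where $g_i=\varphi_{i+1}-\varphi_i-\sum_au_{i,a}(\varphi_{i+1}(\cdot-\gamma_a)-\varphi_{i+1})$. The first-order terms in $g_i$ cancel, so $|g_i|\le CL^{-4}$, and $\sum g_i=0$. By \eqref{eq:smooth}, $\|\hat X_i(g_i)\|\le CL^{-2}$.

Next we remove the oscillating part of $J_i$. Choose a basis vector $\gamma$ with $\chi(\gamma)^2=e^{\mathrm i\vartheta}\ne1$ and put
\[
\tilde J_i=J_i+\frac{\tau_\gamma J_i+\tau_{-\gamma}J_i-2J_i}{2-2\cos\vartheta}.
\]
Then $j(\tilde J_i)=j'(\tilde J_i)=0$. Summing by parts twice, we see that replacing $J_i$ by $\tilde J_i$ costs $O(L^{-2})$ per time step. Since $k/L^2\to0$, it is enough to show that $S(\tilde J)\to0$ in $L^2$, where for a sequence $d=(d_i)$ we write
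\[
S(d)=\sum_{i<k}\sum_x\varphi_{i+1}(x)\,\tau_xd_i(\eta_i).
\]

Suppose that each $d_i$ is bounded and $\ell$-local. By \eqref{eq:orth} and the triangle inequality in time,
\begin{equation}\label{eq:b1}
\|S(d)\|\le C\,k\,\frac\ell L\max_i\|d_i\| .
\end{equation}
For a second bound, split $d_i$ by Lemma \ref{lem:split}. The time-$i$ term of $S(d^0)$ has zero mean given $\omega_i$. By the conditional independence of Section \ref{sec:shuffle}, it is orthogonal to all later terms. The time-$i$ term of $S(d^1)$ has zero mean given $\omega_{i-1}$, so it is orthogonal to all earlier terms. Therefore
\begin{equation}\label{eq:b2}
\|S(d)\|\le C\sqrt k\,\frac\ell L\max_i(\|d^0_i\|+\|d^1_i\|)+k\max_i\|d_i^2\| .
\end{equation}

Let $\ell_m=2^m\ell_0$. Decompose $\tilde J_i=\sum_{m\ge0}d_{m,i}$, with
\[
d_{0,i}=\tilde J_i-\E[\tilde J_i\mid\G_{\ell_0}],\qquad d_{m,i}=\E[\tilde J_i\mid\G_{\ell_{m-1}}]-\E[\tilde J_i\mid\G_{\ell_m}].
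\]
By the Gibbs property, $d_{m,i}$ is $\ell_m$-local. By Corollary \ref{cor:J} the series converges in $L^2$, and $\|d_{m,i}\|\le C\ell_m^{-2+\eps}$ for $m\ge1$.

In case (A), keep $\ell_0$ fixed. Use \eqref{eq:b2} for $m=0$ and \eqref{eq:b1} for $m\ge1$. This gives
\[
\|S(\tilde J)\|\le C(\ell_0)\frac{\sqrt k}L+C\frac kL\,\ell_0^{-1/2}.
\]
Let $L\to\infty$ and then $\ell_0\to\infty$.

In case (B), take $\ell_0=\lceil L^\eps\rceil$ and $N=3/\eps$. Use \eqref{eq:b2} when $\ell_m\le L$ and \eqref{eq:b1} when $\ell_m>L$. For $k\le L^2$ this gives
\[
\|S(\tilde J)\|\le CL^{3\eps}\frac{\sqrt k}L+CL^\eps\frac k{L^2}+\frac CL .
\]
For admissible $(k,L)$ this tends to zero once $\eps$ is small enough.
\end{proof}

\subsection{Alternating resampling in a box}\label{sec:gap}
Fix the configuration outside $Q_\ell$, and consider the finite set of its completions. Their height functions form a distributive lattice, and any two ordered ones are joined by a monotone sequence of single-face flips. In case (A), let $\Omega$ be the set of all completions. In case (B), let $\Omega$ consist of those in the event
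\[
\mathcal A=\{|\hat h(f)-\hat h(f_*)|\le H\text{ for all }f\in Q_{\ell+1}\},
\]
where $f_*$ is a corner of $Q_{\ell+1}$ and $H\ge1$. If non-empty, this is an interval of the lattice. Let $P_0$ and $P_1$ be the orthogonal projections that resample the even and the odd faces of $Q_\ell$ under the conditional measure on $\Omega$. We let them act on functions of mean zero.

\begin{prop}\label{prop:gap}
In case (B), $\|P_0P_1\|_{\rm op}\le1-c\,\ell^{-2}H^{-9}$.
\end{prop}

\begin{proof}[Proof of Lemma \ref{lem:split}]
Suppose that $\|P_0P_1\|_{\rm op}\le1-\lambda$. Since $\|P_0+P_1\|_{\rm op}\le1+\|P_0P_1\|_{\rm op}$, we have $2-P_0-P_1\ge\lambda$. Given $d$ of mean zero on $\Omega$, solve $(2-P_0-P_1)g=d$ and put $d^i=g-P_ig$ for $i=0,1$. Then $d=d^0+d^1$ and $\|d^0\|^2+\|d^1\|^2=\la g,d\ra\le\|d\|^2/\lambda$.

In case (A), a function fixed by both projections is constant, because flips connect $\Omega$. By compactness one can take $\lambda=\lambda(\ell)>0$ for all boundary conditions and all $K\in\mathcal K$.

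In case (B) take $H=\ell^{\eps/5}$. By \eqref{eq:mom}, $\pi(\mathcal A^c)$ decays faster than any power of $\ell$. The same then holds for the norm of
\[
d^2=d\,\mathbf 1_{\mathcal A^c}+\E[d\mid\G_\ell,\mathcal A]\,\mathbf 1_{\mathcal A}.
\]
Apply the construction to $d-d^2$ on $\Omega$, and extend $d^0,d^1$ by zero outside $\mathcal A$. They then have zero mean also under the unconstrained resampling. Proposition \ref{prop:gap} gives the bound on their norms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
We first bound the gap of a non-local dynamics, following \cite{LT}.

\emph{Beads.} Thread $m$ is the zig-zag line of edges between the diagonals $x_1+x_2=2m+1$ and $x_1+x_2=2m+2$. A dimer on a thread is a \emph{bead}. Its position $t\in\Z+1/2$ is the value of $x_1-x_2$ at its midpoint. Its endpoints are at the odd integer $o(t)$ and the even integer $e(t)$ nearest to $t$. Matchings correspond to bead configurations in which, for each $m$, the numbers $e(t)$ from thread $m$ interlace with the numbers $o(t)$ from thread $m+1$. With the appropriate orientation, an upward flip moves one bead by $+1$. So $\Omega$ is the set of interlacing configurations between a lowest and a highest one.

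Given the other beads, the allowed positions of a bead $y$ form an interval $I_y$. Along a stretch of a thread without beads, $\hat h$ changes at each step by at least $c$, always in the same direction, by \eqref{eq:pos}. Hence $|I_y|\le CH$. In the \emph{bead dynamics}, each bead is resampled uniformly in $I_y$ at rate one.

Run two copies with heights $h\ge h'$, and let $V=\sum_f(h(f)-h'(f))$. Then $V\le V_{\max}:=C\ell^2H$. Couple the updates of each bead so that the order is preserved, with equal outcomes when $I_y=I'_y$. When $I_y\ne I'_y$ and $|I_y|\ge2$, we require that the difference of the new positions be non-constant, and that each of its values have probability at least $cH^{-2}$. For intervals of different lengths, the quantile coupling does this. For equal lengths, take the translation coupling and exchange the partners of two adjacent points.

\emph{The drift of $V$ is non-positive.} It suffices to treat configurations that differ by a unit move of one bead. The update of that bead contributes $-1$. The move raises exactly one of $o(t)$ and $e(t)$ by $2$. Say it is $o(t)$, and that the bead is on thread $m$. Only two other intervals can change, those of the two neighboring beads on thread $m-1$. Let $t'$ be the position of the bead on thread $m-2$ that lies between these two. Interlacing bounds the lower one from above by $\min(o(t),e(t'))-1/2$. It bounds the upper one from below by $\max(o(t),e(t'))+1/2$. The sum of these bounds increases by $2$, and the constraints that define $\Omega$ can only reduce the increase. So the two midpoints together rise by at most $1$.

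\emph{The fluctuations of $V$.} Suppose that $h(f)>h'(f)$ and that $h$ cannot be flipped down at $f$. Then for some neighbor $f'$, the difference $h(f')-h(f)$ takes the larger of its two possible values. This forces $h(f')>h'(f')$, and $\hat h(f')\ge\hat h(f)+c$ by \eqref{eq:pos}. Iterating, we reach within $CH$ steps a face where $h>h'$ and $h$ can be flipped down. There are at least $V/(2H)$ faces with $h>h'$. So at least $cV/H^3$ beads have different positions in the two copies and satisfy $|I_y|\ge2$. The update of such a bead changes $V$ with probability at least $cH^{-2}$. Thus $V$ jumps at rate at least $cV/H^5$, by integer amounts of size at most $CH$.

The function $\Phi(V)=V(1+\log(V_{\max}/V))$ is increasing, is bounded by $V_{\max}$, and has $\Phi''=-1/V$. By Taylor's formula, as long as $V\ge1$ the drift of $\Phi(V)$ is at most $-cVH^{-5}/(V+CH)\le-cH^{-6}$. So the expected coalescence time is at most $C\ell^2H^7$, and the bead dynamics has spectral gap at least $c\ell^{-2}H^{-7}$. Apply the Poincar\'e inequality on each interval $I_y$. It shows that the rate-one heat-bath dynamics on single faces has gap at least $\lambda_0:=c\ell^{-2}H^{-9}$.

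\emph{Alternating updates.} Call a chain a time-ordered sequence of heat-bath updates in which consecutive faces are equal or adjacent. The probability of a chain of length $m=\lceil100T\rceil$ in $[0,T]$ is at most $|Q_\ell|(5T)^m/m!\le|Q_\ell|e^{-T}$. Updates at non-adjacent faces commute. So when there is no such chain, the updates in $[0,T]$ can be rearranged into a subsequence of $m$ even-odd sweeps.

The censoring inequality \cite[Th.~1.1]{PW} says that in a monotone system started from the top, omitting updates gives a stochastically larger law; the symmetric statement holds from the bottom. Hence, after $m$ sweeps, the expected volumes started from the top and from the bottom differ by at most $C_\ell e^{-\lambda_0T}$. By monotone coupling, the same bound holds for the total variation distance to equilibrium from any initial state. Letting $T\to\infty$, the spectral radius of $P_0P_1$ is at most $e^{-\lambda_0/100}$. This spectral radius equals $\|P_0P_1\|_{\rm op}^2$.
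\end{proof}

\section{Variance and central limit theorem}\label{sec:var}

In this section $\varphi$ is radial, and positive exactly on the open unit disc. Let $(k,R)$ be admissible, and let $x\in\Gamma$ satisfy $|x-s_k|\le CR$. Put
\[
A_k(x)=\hat X_k(x)-\hat X^R_k(x),\qquad\kappa=\frac{\Cov(A_k(x),A_0(0))}{\log R}.
\]
By Theorem \ref{th:transport} and \eqref{eq:smooth},
\begin{equation}\label{eq:dec}
U:=\hat X_k(x)-\hat X_0(0)=A_k(x)-A_0(0)+O(1).
\end{equation}

\subsection{Reduction to a covariance}

\begin{prop}\label{prop:red}
We have $\kappa\ge-o(1)$ and $\Var\,U=(\pi^{-2}-2\kappa+o(1))\log R$. For each $a\in\mathbb R$,
\[
\big|\E e^{\mathrm iaU/\sqrt{\log R}}-e^{-a^2/(2\pi^2)}\big|\le Ca^2|\kappa|+o(1).
\]
\end{prop}

\begin{proof}
The variance formula follows from \eqref{eq:dec} and Lemma \ref{lem:var}. Let $\Lambda$ be the set of faces in $B_{3R}$, and take $|y|=5R$. Then $U=F-W$, where
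\begin{align*}
F&=\hat X_k(x)-\hat X^R_0(y)=A_k(x)+O(1),\\
W&=\hat X_0(0)-\hat X_0^R(y)=A_0(0)+O(1).
\end{align*}
Condition on $\G_\Lambda$ at time zero, and measure heights relative to the exterior of $\Lambda$. The weight of a configuration is a product of one exponential factor per face. So by the FKG inequality, the heights in $\Lambda$ together with the independent creation variables are associated. Both $F$ and $W$ are increasing functions of them. By Corollary \ref{cor:clt},
\[
0\le\E\,\Cov(F,W\mid\G_\Lambda)=\Cov(F,W-\E[W\mid\G_\Lambda])=(\kappa+o(1))\log R .
\]
Newman's inequality \cite{Newman} states that for associated $F,W$,
\[
|\E e^{\mathrm i(aF+bW)}-\E e^{\mathrm iaF}\,\E e^{\mathrm ibW}|\le C|ab|\Cov(F,W).
\]
Apply it conditionally on $\G_\Lambda$ to $F/\sqrt{\log R}$ and $W/\sqrt{\log R}$, with $b=-a$. By Corollary \ref{cor:clt} at time $0$, the conditional characteristic function of the second variable tends in $L^1$ to the constant $e^{-a^2/(4\pi^2)}$. By the same corollary at time $k$, the unconditional characteristic function of the first has the same limit.
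\end{proof}

\subsection{Away from the characteristic}
Every height is within a bounded amount of a value of $X_k$, and $s_k-ku=o(L)$. So Theorem \ref{th:main}(ii) follows from Proposition \ref{prop:red} and the next statement.

\begin{prop}\label{prop:off}
If $|x-s_k|=100R$, then $\kappa\to0$.
\end{prop}

A \emph{bump of scale $r$} is a smooth function supported in a disc of radius $Cr$, whose derivatives of order $m\le4$ are $O(r^{-m})$. We need the following approximate superharmonicity, which is proved in Section \ref{sec:super}.

\begin{prop}\label{prop:super}
Let $\Psi\ge0$ be a bump of scale $r$ supported in $B_{Cr}$. Let $F\in L^2$ be a function of $\eta_0$ and of the creation variables. Assume that $F$ is increasing in the initial heights within distance $r$ of the support of $\Psi$, when the other heights are fixed. Then
\[
\Cov(F,\hat X_0(-\Delta\Psi))\ge-C\|F\|\,r^{-1/200}.
\]
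\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:off}]
Let $y\in\Gamma$ be a closest point to $x-s_k$, and let $F=\hat X_k(x)-\hat X_0(y)$. This variable is increasing in the initial heights in $B_{20R}$. By Theorem \ref{th:transport}, $F=A_k(x)-A_0(y)+o(1)$, so $\|F\|\le C\sqrt{\log R}$. By Lemma \ref{lem:var}, $\Cov(A_0(y),A_0(0))=O(1)$. As $\kappa\ge-o(1)$, it remains to show that $\Cov(F,A_0(0))\le o(\log R)$.

Write $\varphi-\frac14\varphi(\cdot/2)=-\Delta\psi$, with $\psi$ radial and supported in $B_2$. By the divergence theorem, $\psi$ is strictly decreasing in $|z|$ on $(0,2)$. Put $\psi_r=\psi(\cdot/r)$ and
\[
\mu_r=\Cov(F,\hat X^r_0(0)-\hat X_0^{2r}(0)).
\]
Up to a discretization error $O(r^{-1}\log R)$, this equals $\Cov(F,\hat X_0(-\Delta\psi_r))$. Since $\psi_{2r}-\psi_r\ge0$, Proposition \ref{prop:super} gives $\mu_r\le\mu_{2r}+Cr^{-1/200}\log R$. Fix $\delta>0$. Summing this inequality, we get $\mu_r\le\mu_R+o(1)$ uniformly over $r=2^{-i}R\ge R^\delta$. By Lemma \ref{lem:var}, the scales below $R^\delta$ contribute at most $C\sqrt\delta\log R$. So
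\begin{equation}\label{eq:descent}
\Cov(F,A_0(0))\le C\big(\sqrt\delta+\max(\mu_R,0)+o(1)\big)\log R .
\end{equation}

To bound $\mu_R$, let $\nu$ be the weights that define $X^R(0)$, and let $\Psi=\sum_{y'}\nu(y')\psi_{4R}(\cdot+y')$. On $B_{2R}$ we have $\Psi\ge\psi(3/4)$. Hence $C_0\Psi\ge\psi_R$ for a constant $C_0$, and Proposition \ref{prop:super} gives
\[
\mu_R\le C_0\Cov(F,\hat X_0(-\Delta\Psi))+o(1).
\]
By translation invariance, the average over $y'$ can be moved from $\Psi$ to $F$:
\[
\Cov(F,\hat X_0(-\Delta\Psi))=\Cov\big(\hat X^R_k(x)-\hat X^R_0(y),\ \hat X_0^{4R}(0)-\hat X_0^{8R}(0)\big)+o(1).
\]
On the right, the first variable is $o(1)$ by Theorem \ref{th:transport}, and the second is $O(1)$ by \eqref{eq:smooth}. Thus $\mu_R\le o(1)$. Insert this in \eqref{eq:descent} and let $\delta\to0$.
\end{proof}

\subsection{Approximate superharmonicity}\label{sec:super}
Here everything takes place at time zero. We use repeatedly that $\|\hat X(x)\|\le C\sqrt{\log r}$ for $|x|\le r^2$, in order to bound discretization errors.

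\begin{Lemma}\label{lem:harm}
Let $\psi$ be a bump of scale $r$ supported in $B_{r^2}$. Let $\Lambda$ contain all faces within distance $r^{1.01}$ of its support. Then $\|\E[\hat X(\Delta\psi)\mid\G_\Lambda]\|\le Cr^{-0.9}$.
\end{Lemma}

\begin{proof}
Write $\nabla\psi=V_1\gamma_1+V_2\gamma_2$. Summation by parts gives
\[
\hat X(\Delta\psi)=-\sum_{x\in\Gamma}\sum_aV_a(x)\hat Y_a(x)+O(r^{-1}\sqrt{\log r}).
\]
By the tower property, it suffices to condition on the exterior of a box of size $\ell=cr^{1.01}$ centered near the support. Apply \eqref{eq:ext} with $\eps=1/200$. There are $O(r^2)$ terms, and $|V_a|\le C/r$. So the error in \eqref{eq:ext} contributes $O(r\ell^{-2+4\eps})$.

The terms with $\beta$ carry the factor $\chi(x)^2$. One summation by parts bounds their sum by $O(\ell^{-1+3\eps})$. By \eqref{eq:j}, the terms with $\alpha$ form a Riemann sum for a constant multiple of $\int\alpha\,\bar\partial\psi$, again with error $O(\ell^{-1+3\eps})$. The integral vanishes because $\alpha$ is holomorphic. All these errors are $O(r^{-0.9})$.
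\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:super}]
Let $s=r^{0.99}$ and $t=s^{0.9}$, and let $\Lambda$ be the set of faces in $B_s$. Let $\sigma_0$ be the density $\varphi$ rescaled to $B_{s/2}$. Let $\sigma_-$ and $\sigma_+$ be radial probability densities, smooth on scale $t$, supported in $\{s-2t<|z|<s-t\}$ and $\{s+t<|z|<s+2t\}$ respectively.

We have $\sigma_0-\sigma_-=-\Delta\psi$, where $\psi$ is radial, supported in $B_{s-t}$, and has derivatives of order $m\ge0$ of size $O(t^{-m})$. A partition of unity splits $\psi$ into $O(s^{0.3})$ bumps of scale $s^{0.85}$. Since $(s^{0.85})^{1.01}=o(t)$, Lemma \ref{lem:harm} applies to each of them. Hence
\[
\|\E[\hat X(\sigma_0-\sigma_-)\mid\G_\Lambda]\|\le Cs^{0.3-0.765}.
\]
Next, $\sigma_--\sigma_+$ is the divergence of a radial vector field of size $O(1/s)$, supported on an annulus of area $O(st)$. Summation by parts and Lemma \ref{lem:cum} give
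\[
\|\hat X(\sigma_--\sigma_+)\|\le C\sqrt{(t/s)\log s}\le Cs^{-0.04}.
\]

Let $g=\sigma_0-\sigma_+$, after normalizing both terms to have sum one on $\Gamma$; this changes them by a relative amount $O(1/t)$. Then $W=\hat X(g)$ is an increasing function of the heights in $\Lambda$, given the exterior, and $\|\E[W\mid\G_\Lambda]\|\le Cs^{-0.04}$. For $y\in\Gamma$ in the support of $\Psi$, apply the FKG inequality in $\Lambda+y$ to $\E[F\mid\eta_0]$ and $\tau_yW$. It gives
\begin{equation}\label{eq:fkg}
\Cov(F,\tau_yW)\ge-C\|F\|s^{-0.04}.
\end{equation}

The function $g$ is even and has sum zero. Its matrix of second moments is $-2bs^2(\mathrm{Id}+O(1/t))$, with $b$ bounded above and below by positive constants. By Taylor's formula, the discrete convolution satisfies $\Psi*g=-bs^2\Delta\Psi+O(s^3/r^3)$. Therefore
\[
\hat X(-\Delta\Psi)=\frac1{bs^2}\sum_{y\in\Gamma}\Psi(y)\,\tau_yW+O\Big(\frac sr\sqrt{\log r}\Big).
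\]
Since $\Psi\ge0$, we can use \eqref{eq:fkg} term by term. The covariance is thus at least $-C\|F\|\big((r/s)^2s^{-0.04}+(s/r)\sqrt{\log r}\big)$, and the bracket is $O(r^{-1/200})$.
\end{proof}

\section{On the characteristic}\label{sec:char}

We now assume (B) and prove Theorem \ref{th:main}(iii). Fix a small $\delta>0$ and let $R=T^{1/2+\delta}$. The pairs $(k,R)$ with $k\le T$ are admissible. Taking $k=T$ in Proposition \ref{prop:red}, and using $\kappa\ge-o(1)$, bounds the upper limit in (iii) by $(1/2+\delta)/\pi^2$. Letting $\delta\to0$ proves the first claim.

Let $x_k\in\Gamma$ be a closest point to $ku$, and let $\kappa_k$ be the corresponding value of $\kappa$. We will show that, with $C$ independent of $\delta$,
\begin{equation}\label{eq:ces}
\limsup_{T\to\infty}\frac1T\sum_{k\le T}|\kappa_k|\le C\sqrt\delta .
\end{equation}
This suffices. Indeed, by Proposition \ref{prop:red} and letting $\delta\to0$, the distance between the variance ratio in (iii) and $(2\pi^2)^{-1}$ tends to zero in Ces\`aro mean. So does the distance between the characteristic function and the Gaussian one, at each rational point. A diagonal argument gives a single set of density one along which all these distances tend to zero.

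The proof of \eqref{eq:ces} rests on an exact identity.

\begin{Lemma}\label{lem:wave}
If the face $f$ is even at time $k$, then
\[
h_{k+1}(f)+h_k(f)-\frac12\sum_{f'\sim f}h_k(f')=M^+_{k,f}+M^-_{k,f},
\]
where each of the two families $(M^+_{k,f})$ and $(M^-_{k,f})$ is bounded, centered and orthogonal.
\end{Lemma}

\begin{proof}
Let $\bar h$ be the average of the four neighboring heights. If $f$ carries one dimer, then $h_k(f)-\bar h$ and $h_{k+1}(f)-\bar h$ are opposite, and we set $M^\pm=0$. If $f$ is empty, then $h_k(f)=\bar h$; we set $M^-=0$ and $M^+=h_{k+1}(f)-\bar h=\pm1/2$. If $f$ carries two dimers, then $h_{k+1}(f)=\bar h$; we set $M^+=0$ and $M^-=h_k(f)-\bar h=\pm1/2$. Given $\omega_k$, all these signs are fair and independent. Moreover, the signs in $M^+$ are independent of the past, and those in $M^-$ are independent of the future.
\end{proof}

Since $h_k(f)=h_{k-1}(f)$ for even $f$, the left side is a discrete wave operator applied to the height. After taking expectations, it is the linear recursion that underlies the computation of edge probabilities by shuffling \cite{Propp}.

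\begin{proof}[Proof of \eqref{eq:ces}]
In the original coordinates of $\Z^2$, put
\[
\mathcal L=(u\cdot\nabla)^2-\tfrac12(\partial_1^2+\partial_2^2).
\]
By \cite[Th.~2.3 and the comments after it]{CT}, $u$ is the point where the limit shape of the Aztec diamond $\{|x_1|+|x_2|\le1\}$ has slope $\rho$. This point lies strictly inside the arctic circle \cite{CEP}, so $u_1^2+u_2^2<1/2$, where $u_1,u_2$ here denote the coordinates of $u$. Hence $-\mathcal L$ is the Laplacian of some Euclidean structure. Changing the mollifier changes $A_k$ by $O(1)$, so we may take $\varphi$ radial for this structure. Then $\varphi-\frac14\varphi(\cdot/2)=\mathcal Lg$ for some $g\in C_c^\infty(\mathbb R^2)$.

Let $a:[0,1]\to[0,1]$ be smooth, supported in $(0,1)$ and equal to $1$ on $[\delta,1-\delta]$. For $T^\delta\le r\le T^{1/2-\delta}$, put
\[
\theta(k,f)=\frac1T\,a\Big(\frac kT\Big)\,g\Big(\frac{f-ku}r\Big).
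\]
Multiply the centered identity of Lemma \ref{lem:wave} by $\theta(k,f)$ and sum over $k$ and over even $f$. By orthogonality, the right side has norm $O(r/\sqrt T)$. On the left side, the coefficient of $\hat h_k(f)$, for $f$ odd at time $k$, is
\begin{multline*}
\theta(k+1,f)+\theta(k-1,f)-\frac12\sum_{f'\sim f}\theta(k,f')\\
=\frac1{Tr^2}\Big[a\Big(\frac kT\Big)(\mathcal Lg)\Big(\frac{f-ku}r\Big)+O\Big(\frac1r+\frac rT\Big)\Big].
\end{multline*}
The heights of the odd faces at time $k$ are exactly the values of $X_{k+1}$. Each of those involved has norm $O(\sqrt{\log T})$, by \eqref{eq:dec}. Shifting $k$ or $f$ by one unit changes the coefficients only within the stated error. Thus, with a constant depending on $\delta$,
\[
\Big\|\frac1T\sum_ka(k/T)\big(\hat X^r_k(x_k)-\hat X^{2r}_k(x_k)\big)\Big\|\le C_\delta T^{-\delta}\sqrt{\log T}.
\]
Sum this over dyadic $r$ in $[T^\delta,T^{1/2-\delta}]$. By Lemma \ref{lem:var}, the remaining scales in $A_k(x_k)$, namely those below $T^\delta$ and those between $T^{1/2-\delta}$ and $R$, contribute at most $C\sqrt{\delta\log T}$ in norm. So for large $T$,
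\[
\Big\|\frac1T\sum_ka(k/T)A_k(x_k)\Big\|\le C\sqrt{\delta\log T}.
\]
Taking the covariance with $A_0(0)$ gives $T^{-1}\sum_ka(k/T)\kappa_k\le C\sqrt\delta$. Since $-o(1)\le\kappa_k\le C$ uniformly in $k\le T$, the bound \eqref{eq:ces} follows.
\end{proof}

\end{document}
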